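\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eu}{\mathbf{h}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
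\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Quantum cohomology and Cherednik algebras]
{Quantum cohomology of symplectic orbifolds and supports of modules
over rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The quantum cohomology of a symplectic resolution is expected to control the
representation theory of its quantizations. In the program of Bezrukavnikov
and Okounkov (see \cite{Ok,BMO,E}), the K\"ahler parameter is the exponential
of the quantization parameter. The quantum connection should be singular
exactly where the representation theory degenerates, and its residues should
describe the modules with small support.

An early instance is \cite[Section 4.3]{BE}. For the Cherednik algebra of
$S_n$, the number of irreducible modules killed by the KZ functor is the rank
of a residue of the quantum connection of the Hilbert scheme \cite{OP}, as
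Bezrukavnikov and Okounkov had conjectured. The eigenvalues of this residue
are proportional to the codimensions of supports. This was verified by
computing the two sides separately. Such an approach is unavailable for most
reflection groups $W$: apart from $S_n$, $G(r,1,n)$ and $G_4$, no irreducible
one admits a symplectic resolution of $(\h\oplus\h^*)/W$ \cite{B}.

The goal of this paper is to prove the correspondence between residues and
supports for every finite group $W\subset GL(\h)$ and all parameters, using
the orbifold $X=[(\h\oplus\h^*)/W]$ in place of a resolution. To do so, we
compute its quantum connection in closed form.

More specifically, let a two-dimensional torus scale $\h$ and $\h^*$ with
weights $t_1,t_2$, and put $\hbar=t_1+t_2$. The divisor classes of $X$
correspond to conjugacy classes of reflections. So its small quantum product
and the Cherednik algebra $H_c(W,\h)$ depend on the same parameter $c$. We
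identify the orbifold cohomology of $X$ with the Grothendieck group of
category $\OO_c$, with its basis of standard modules $\Delta(\tau)$,
$\tau\in\Irr W$. Let $h_\tau$ be the lowest Euler weight of $\Delta(\tau)$,
and put $x_{\sigma\tau}=2\pi i(h_\sigma-h_\tau)$.

Our first result (Theorem \ref{formula}) says that quantum multiplication by
divisors differs from the classical one by $\hbar\Omega$, where $\Omega$ is
the matrix of $1$-forms with off-diagonal entries
$$
\Omega_{\sigma\tau}=-\la\beta(x_{\sigma\tau})\chi_\tau,\chi_\sigma\ra\,
dx_{\sigma\tau}.
$$
Here $\beta(x)$ is the class function
\begin{equation}\label{beta}
\beta(x)(g)=\sum_\theta\Big(\frac{e^{\theta x}}{e^x-1}-\frac1x-\theta
+\frac12\Big),
\end{equation}
and $e^{2\pi i\theta}$, $0\le\theta<1$, runs over the eigenvalues of $g$ on
$\h^*$ with multiplicities. The diagonal entries are determined by the
condition that $\Omega$ kill the unit.

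Our second result (Theorem \ref{main}) describes the residue $R$ of $\Omega$
at an arbitrary point $c$. It is a symmetric integer matrix. Its
indecomposable diagonal blocks are the blocks of $\OO_c$, and its diagonal
entries $\delta(\tau)$ are constant on blocks. For every irreducible
$L\in\OO_c$,
$$
R[L]=\big(\codim\Supp L+\delta(\tau')\big)[L]
$$
modulo modules with support of smaller dimension. Here $L(\tau')$ is any
constituent of the parabolic restriction of $L$ to a generic point of its
support. It follows that the quantum connection is singular exactly where
$\OO_c$ is not semisimple, and that the rank of $R$ is the number of
irreducible modules killed by the KZ functor. For a complex reflection group,
the corank of $R$ is the number of irreducible representations of the Hecke
algebra.

The link between the two subjects is that the off-diagonal residues, which
come from Hodge integrals, are up to sign the coefficients of a Jantzen sum
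formula. On the geometric side, a vanishing theorem shows that $R$ commutes
with the parabolic induction and restriction functors of \cite{BE}. This
makes an induction on $\dim\h$ possible.

The quantum product was known for symmetric groups \cite{OP,BG} and cyclic
groups \cite{BGP,CCIT}, as well as for Hilbert schemes and symmetric products
of $A_r$-surfaces \cite{MO,CG}. We are not aware of a computation for general
reflection groups. Our use of Mumford's relation to expand in $\hbar$ follows
the method of \cite{BG,BGP}. On the algebraic side, Etingof \cite{E}
conjectured a description of supports for wreath products by Casimir
operators. Shan and Vasserot \cite{SV} treated $G(r,1,n)$, and Losev and
Shelley-Abrahamson \cite{LS} counted the modules with given support for
exceptional Coxeter groups, case by case. Our proofs use no classification.

{\bf Remark.} The program of Bezrukavnikov and Okounkov also predicts that the
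global monodromy of the quantum connection comes from derived equivalences. We
do not prove this. Our results concern the connection itself, its residues,
and its local monodromy.

\section{Rational Cherednik algebras}

\subsection{The category $\OO_c$}

Let $W\subset GL(\h)$ be a finite group, $n=\dim\h$, and $S$ the set of
reflections in $W$. We use the conventions of \cite{BE}. Thus $s\in S$ has
eigenvectors $\alpha_s\in\h^*$, $\alpha_s^\vee\in\h$ with eigenvalues
$\lambda_s,\lambda_s^{-1}\ne1$, and $(\alpha_s,\alpha_s^\vee)=2$. For an
invariant function $c:S\to\CC$, the algebra $H=H_c(W,\h)$ is generated by
$W\ltimes S\h^*$ and $W\ltimes S\h$, with
$$
[y,x]=(y,x)-\sum_{s\in S}c_s(y,\alpha_s)(x,\alpha_s^\vee)s,
\qquad x\in\h^*,\ y\in\h.
$$
Put $c'_s=2c_s/(1-\lambda_s)$. The Euler element
$\eu=\sum x_iy_i+n/2-\sum c'_ss$ grades $H$, with $\deg\h^*=1$ and
$\deg\h=-1$.

Let $\OO_c$ be the category of $H$-modules finitely generated over $S\h^*$ on
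which $\h$ acts locally nilpotently \cite{GGOR}. For $\tau\in\Irr W$, with
character $\chi_\tau$ and dimension $d_\tau$, it contains the standard,
costandard and irreducible modules $\Delta(\tau),\nabla(\tau),L(\tau)$. Their
lowest $\eu$-weight is $h_\tau=n/2-\sum c'_s\chi_\tau(s)/d_\tau$.

We identify the complexified Grothendieck group of $\OO_c$ with the space
$K=K(W)$ of class functions, so that
$[\Delta(\tau)]=[\nabla(\tau)]=\chi_\tau$. It carries the usual Hermitian
product, and an operator $A$ on $K$ has entries
$A_{\sigma\tau}=\la A\chi_\tau,\chi_\sigma\ra$. We will use the class
functions
$$
f(g)=\dim\h^g,\qquad p_k(g)=\tr(g^k|_{\h^*})\quad(k\in\ZZ).
$$

The \emph{blocks} are the classes of the equivalence relation on $\Irr W$
generated by $[\Delta(\tau):L(\sigma)]\ne0$. This condition implies that
$k=h_\sigma-h_\tau\in\ZZ_{\ge0}$ and $\sigma\subset S^k\h^*\otimes\tau$. We
have an orthogonal decomposition $K=\bigoplus K_B$ over the blocks.

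Define a matrix $J$ by
$$
J_{\sigma\tau}=\la p_k\chi_\tau,\chi_\sigma\ra\quad\text{if }
k=h_\sigma-h_\tau\in\ZZ\setminus\{0\},\qquad J_{\sigma\tau}=0
\quad\text{otherwise}.
$$
Since $p_k$ is a virtual character and $p_{-k}=\overline{p_k}$, this is a
symmetric integer matrix. Put
\begin{equation}\label{R}
\delta(\tau)=\frac1{d_\tau}\sum_\sigma J_{\tau\sigma}d_\sigma,\qquad
R={\rm diag}(\delta)-J.
\end{equation}
We will see in Section 3 that $R$ is the residue of $\Omega$.

\subsection{Parabolic induction and restriction}\label{parab}

Let $b\in\h$ and $P=W_b$. The \emph{rank} of this parabolic subgroup is
$\codim\h^P$. For $M\in\OO_c$, write $\codim M$ for the codimension of its
support in $\h$. Let $K_j\subset K$ be spanned by the classes of irreducible
modules with $\codim L\ge j$. Thus $K_n$ is spanned by the finite dimensional
ones, and $K_{n+1}=0$.

We need the following facts from \cite[Sections 3.5--3.8]{BE}. There are exact
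functors $\Res_b$, $\Ind_b$ between $\OO_c(W,\h)$ and $\OO_c(P,\h/\h^P)$, and
$\Ind_b$ is right adjoint to $\Res_b$. On Grothendieck groups they are the
usual restriction and induction of class functions. Supports are unions of
strata of the stratification by stabilizers, and $\Res_bM\ne0$ if and only if
$b\in\Supp M$. Moreover,
\begin{equation}\label{codim}
\codim\Res_bM\ge\codim M,\qquad\codim\Ind_bM'\ge\codim M'.
\end{equation}
Indeed, $\Res_bM$ is obtained by completing $M$ at $b$. The module $\Ind_bM'$
lies in the module over the completed algebra attached to $M'$, so an
invariant polynomial vanishing on the preimage of $\Supp M'$ in $\h$ acts on
it nilpotently.

\subsection{Adjoining scalars}

Assume $n>0$. Call $W$ \emph{saturated} if it contains the group of scalars
$\mu_N$ for some $N\ge2$ divisible by the orders of all elements of $W$. Any
$W$ is contained in a saturated group $\widetilde W=W\mu_N$, and we extend $c$
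to $\widetilde W$ by zero. Every $\tau\in\Irr W$ extends to some
$\tilde\tau\in\Irr\widetilde W$.

\begin{lemma}\label{scalars}
(i) The restriction of $L(\tilde\tau)$ to $H_c(W,\h)$ is $L(\tau)$.

(ii) We have $\delta(\tilde\tau)=\delta(\tau)$, and the restriction
$K(\widetilde W)\to K(W)$ commutes with $R$. If $J_{\sigma\tau}\ne0$, then
$J_{\tilde\sigma\tilde\tau}\ne0$ for some extension $\tilde\sigma$ of
$\sigma$.
\end{lemma}

\begin{proof}
We have $\Delta(\tilde\tau)=\Delta(\tau)$. Submodules of $\Delta(\tau)$ are
graded, and $\mu_N$ acts by scalars in each degree. This gives (i).

Clearly $h_{\tilde\tau}=h_\tau$. All constituents of $p_k\chi_{\tilde\tau}$
have the same central character on $\mu_N$. Irreducible representations of
$\widetilde W$ with a given such character restrict to distinct irreducible
representations of $W$. So the decomposition of $p_k\chi_{\tilde\tau}$
restricts term by term to that of $p_k\chi_\tau$. This gives (ii).
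\end{proof}

\subsection{A sum formula}

The next proposition is a Jantzen sum formula. Its proof uses the deformed de
Rham complex of \cite{DO}.

\begin{proposition}\label{sum}
For every $\tau$ there is a module $Q(\tau)\in\OO_c$ with the same set of
irreducible constituents as the radical of $\Delta(\tau)$, such that
$$
[Q(\tau)]=\sum_{\sigma:\ h_\sigma-h_\tau\in\ZZ_{>0}}
J_{\sigma\tau}\chi_\sigma.
$$
\end{proposition}

\begin{proof}
Work over $\CC[[t]]$ with the parameter $(1+t)c$. Let $\Delta,\nabla$ be the
standard and costandard modules attached to $\tau$, graded so that $\tau$ has
degree $0$. The differences $(1+t)(h_\sigma-h_\tau)$ are never nonzero
integers, so $\Delta$ is irreducible over $\CC((t))$. Hence the canonical map
$\Delta\to\nabla$ is injective, and the graded pieces of its cokernel $Q$ have
finite length.

The modules $t^iQ/t^{i+1}Q$ are quotients of $Q/tQ=\nabla(\tau)/L(\tau)$. They
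vanish for large $i$, since the lowest weights of their constituents lie in
finitely many degrees. Let $Q(\tau)$ be their direct sum. It has the required
constituents.

For $M=\Delta,\nabla$, consider the differentials
$\partial=\sum x_i\otimes\iota_{y_i}$ and $d=\sum y_i\otimes(x_i\wedge)$ on
$M\otimes\Lambda^\bullet\h^*$. A reflection $s$ acts on $\Lambda^\bullet\h^*$
by $1-\frac{1-\lambda_s}{2}\alpha_s\wedge\iota_{\alpha_s^\vee}$. Hence on
$M\otimes\Lambda^l\h^*$ we have
$$
d\partial+\partial d=\eu\otimes1+l-\frac n2+(1+t)\sum_sc'_s\,s\otimes s.
$$

Fix $\sigma$ such that $k=h_\sigma-h_\tau$ is a positive integer, and put
$C_l(M)=\Hom_W(\sigma,M_{k-l}\otimes\Lambda^l\h^*)$. On $C_\bullet(M)$ we get
$d\partial+\partial d=-kt$. The complex $(C_\bullet(\Delta),\partial)$ is a
piece of a Koszul complex, and $(C_\bullet(\nabla),d)$ is a piece of a dual
Koszul complex. So both are exact.

Let $Z_l\subset C_l(\nabla)$ be the kernel of $d$, so that $d$ identifies
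$C_l(\nabla)/Z_l$ with $Z_{l+1}$. Since $d\partial=-kt$ on $Z_{l+1}$, the
modules $Z_l\oplus\partial Z_{l+1}$ form an exact $\partial$-subcomplex of
$C_\bullet(\nabla)$, of colength $\rk Z_{l+1}$ in degree $l$.

Now compute the Euler characteristic of the finite length homology of
$(C_\bullet(\nabla),\partial)$, once from this subcomplex and once from the
exact subcomplex $C_\bullet(\Delta)$. We find
$$
\sum_l(-1)^l\,{\rm length}\,C_l(Q)=\sum_l(-1)^l\rk Z_{l+1}
=\sum_l(-1)^{l-1}l\,\rk C_l(\nabla).
$$
The left side is the coefficient of $\chi_\sigma$ in $[Q(\tau)]$. The right
side is $\la p_k\chi_\tau,\chi_\sigma\ra$, by Newton's identity
$p_k=\sum_l(-1)^{l-1}l\,[S^{k-l}\h^*][\Lambda^l\h^*]$.
\end{proof}

\begin{corollary}\label{blocks}
The blocks are the connected components of the graph on $\Irr W$ with edges
$J_{\sigma\tau}\ne0$. In particular, $R$ preserves each $K_B$.
\end{corollary}

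\begin{proof}
If $\tau\in B$, then $[Q(\tau)]\in K_B$. As $J$ is symmetric, every edge stays
inside a block. Conversely, a constituent of the radical of $\Delta(\tau)$
occurs in $Q(\tau)$, hence in some $\Delta(\sigma)$ with $J_{\sigma\tau}\ne0$
and $h_\sigma-h_\tau>0$. So the claim follows by descending induction on
${\rm Re}\,h_\tau$.
\end{proof}

\section{The quantum connection}

\subsection{Gromov--Witten invariants of $X$}

We recall the definitions, following \cite{AGV,JK,BG}. Let
$e^{2\pi i\theta_j(g)}$, $0\le\theta_j(g)<1$, be the eigenvalues of $g$ on
$\h$, and put $\age(g)=\sum_j\theta_j(g)$. Then
$\age(g)+\age(g^{-1})=n-f(g)$.

Let $Z$ be the center of $\CC W$, with elements $a=\sum a(g)g$ and pairing
$\eta(a,a')=|W|^{-1}\sum a(g)a'(g^{-1})$. The localized equivariant orbifold
cohomology of $X$ is $Z\otimes\CC(t_1,t_2)$, with the pairing
$$
(a,a')=\frac1{|W|}\sum_g\frac{a(g)a'(g^{-1})}{(t_1t_2)^{f(g)}}.
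$$
Its divisor classes are the elements of $Z$ supported on $S$.

Let $\Mb_r$ be the stack of genus zero $r$-pointed twisted stable maps to
$BW$, and $\pi$ its universal curve. Its components are indexed by orbits of
monodromy tuples $(g_1,\dots,g_r)$ with product $1$. Fundamental classes are
normalized so that each tuple contributes $1/|W|$ to the degree over
$\overline M_{0,r}$. A representation of $W$ gives a bundle on the universal
curve, and $R\pi_*\h$ has virtual rank $n-\sum\age(g_i)$.

For a class $\gamma$ on $\Mb_r$, put
$\la a_1,\dots,a_r;\gamma\ra=\int\gamma\prod a_i(g_i)$. The invariants of $X$
are defined by localization:
$$
\la a_1,\dots,a_r\ra^X=
\big\la a_1,\dots,a_r;\,e_T\big(R\pi_*(\h\oplus\h^*)\big)^{-1}\big\ra.
$$
For a divisor class $u$ and $m\ge1$, define operators $A_m(u)$ by
$$
(A_m(u)a,a')=\la a,u,\dots,u,a'\ra^X\qquad(m\text{ copies of }u).
$$
Then $A_1(u)=u\,\cup$ is the Chen--Ruan cup product. Quantum multiplication by
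divisors at the point $u$ is the operator-valued $1$-form
$$
du\star_u=d\sum_{m\ge1}A_m(u)/m!.
$$
The \emph{quantum connection} is $d-z^{-1}du\star_u$; it is flat by the WDVV
equations. By the unit axiom, $A_m(u)1=0$ for $m\ge2$.

We will use three known facts.

(a) If $\gamma$ comes from $\overline M_{0,r}$, then
$\la a_1,\dots,a_r;\gamma\ra=\eta(a_1\cdots a_r,1)\int_{\overline M_{0,r}}\gamma$
\cite{JK}. Recall also that $\int_{\overline M_{0,r}}\psi_i^{r-3}=1$.

(b) (Mumford's relation, \cite{BGP}.) Let $E=R^1\pi_*\h$ and
$E'=R^1\pi_*\h^*$. Then $c(E\oplus E'^\vee)=1$, that is,
$\ch_k(E')=(-1)^{k+1}\ch_k(E)$ for $k\ge1$.

(c) (Tseng's Riemann--Roch formula, \cite{Ts}.) Let $B_m(\theta)$ be the
Bernoulli polynomials, and let $\sB_m:Z\to Z$ multiply the coefficient of $g$
by $\sum_jB_m(\theta_j(g))/m!$. For $m\ge2$, the $\eta$-adjoint of $\sB_m$ is
$(-1)^m\sB_m$. For $k\ge1$,
\begin{align*}
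\la a_1,\dots,a_r&;\ch_k(R\pi_*\h)\ra=
\frac{nB_{k+1}(0)}{(k+1)!}\la a_1,\dots,a_r;\kappa_k\ra
-\sum_i\la\dots,(\sB_{k+1}a_i)\psi^k,\dots\ra\\
&+\sum_{\{I,I'\}}\ \sum_{p+p'=k-1}(-1)^{p'}\sum_\nu
\la a_I,(\sB_{k+1}e_\nu)\psi^p\ra\,\la e^\nu\psi^{p'},a_{I'}\ra.
\end{align*}
Here $e_\nu,e^\nu$ are $\eta$-dual bases of $Z$, and $\{I,I'\}$ runs over the
unordered partitions of the marked points into two sets with at least two
elements each.

\subsection{A vanishing result}

Let $m\ge2$, and let $Y$ be the component of $\Mb_{m+2}$ containing a tuple
$(g,s_1,\dots,s_m,g'^{-1})$ with $s_i\in S$. Thus $g'=gs_1\cdots s_m$, and
$\dim Y=m-1$. Let $G$ be the group generated by the tuple. Call $Y$
\emph{balanced} if $\h^g=\h^{g'}=\h^G$.

\begin{proposition}\label{vanish}
If $Y$ is not balanced, then $e_T(R\pi_*(\h\oplus\h^*))^{-1}$ and
$\ch_{m-1}(R\pi_*\h)$ both have integral zero over $Y$. If $Y$ is balanced,
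then
$$
\int_Ye_T\big(R\pi_*(\h\oplus\h^*)\big)^{-1}=
\frac{(-1)^e(m-1)!\,\hbar}{(t_1t_2)^{f(g')}}\int_Y\ch_{m-1}(R\pi_*\h),
$$
where $e=\age(g)+\sum_i\age(s_i)-\age(g')$.
\end{proposition}

\begin{proof}
Put $f_0=\dim\h^G$. On $Y$, the bundles $R^0\pi_*\h$ and $R^0\pi_*\h^*$ have
rank $f_0$ and trivial rational Chern classes. Let $e,e'$ be the ranks of
$E,E'$. Then $e=\age(g)+\sum\age(s_i)+\age(g'^{-1})-(n-f_0)$, which is the
stated value in the balanced case. Adding the similar formula for $e'$ gives
$$
e+e'=m+2f_0-f(g)-f(g')\le m,
$$
with equality exactly when $Y$ is balanced.

The first integral is $(t_1t_2)^{-f_0}P$, where $P=\int_Ye_T(E)e_T(E')$ is a
homogeneous polynomial in $t_1,t_2$ of degree $e+e'-m+1\le1$. By (b),
$$
e_T(E)e_T(E')=t_1^et_2^{e'}\exp\sum_{k\ge1}(k-1)!\,\ch_k(E)
\big(t_2^{-k}-(-t_1)^{-k}\big).
$$
Substitute $t_2=\hbar-t_1$. Since $\dim Y>0$, we obtain
$$
P\equiv\hbar\,(-1)^{e'+m-1}(m-1)!\,t_1^{e+e'-m}\int_Y\ch_{m-1}(E)
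\pmod{\hbar^2}.
$$
If $Y$ is not balanced, then $P$ has degree $\le0$ and is divisible by
$\hbar$. So $P=0$, and the integral of $\ch_{m-1}(E)$ vanishes too. If $Y$ is
balanced, then $P$ is linear, so the congruence is an equality. It remains to
note that $\ch_{m-1}(E)=-\ch_{m-1}(R\pi_*\h)$.
\end{proof}

\subsection{Computation of the quantum product}

Identify Cherednik parameters with divisor classes, and $K$ with $Z$, by
\begin{equation}\label{dict}
u=-\sum_{s\in S}\frac{2\pi c_s}{\sin(\pi\age(s))}\,s,\qquad
\chi\mapsto\sum_ge^{-\pi i\age(g)}\chi(g^{-1})\,g.
\end{equation}
The unit corresponds to $|W|^{-1}\rho$, where $\rho=\sum d_\tau\chi_\tau$.
Recall the class function $\beta(x)$ from (\ref{beta}), and that
$x_{\sigma\tau}=2\pi i(h_\sigma-h_\tau)$ is linear in $c$.

\begin{theorem}\label{formula}
Under (\ref{dict}) we have $du\star_u=du\cup{}+\hbar\,\Omega$, where
$\Omega$ is determined by
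$$
\Omega_{\sigma\tau}=-\la\beta(x_{\sigma\tau})\chi_\tau,\chi_\sigma\ra\,
dx_{\sigma\tau}\quad(\sigma\ne\tau),\qquad\Omega\rho=0.
$$
In particular, the quantum connection converges near $c=0$ and extends
meromorphically to all $c$. Its coefficients are trigonometric functions, and
its poles are logarithmic.
\end{theorem}

\begin{proof}
Let $\phi:Z\to Z$ multiply the coefficient of $g$ by $e^{\pi i\age(g)}$, and
put $U=\phi(u)$. Since $\lambda_s=e^{-2\pi i\age(s)}$, we have
$U=-2\pi i\sum c'_ss$. So $U$ acts on $\tau$ by $2\pi i(h_\tau-n/2)$.

Let $m\ge2$, and define an operator $I_m$ on $Z$ by
$$
\eta(I_ma,a')=\la a,U,\dots,U,a';\ch_{m-1}(R\pi_*\h)\ra
\qquad(m\text{ copies of }U).
$$
In Proposition \ref{vanish}, write $(-1)^e=e^{\pi ie}$ and distribute this
factor among the marked points. Summing over the components, we get
\begin{equation}\label{AI}
\phi\,A_m(u)\,\phi^{-1}=\hbar\,(m-1)!\,I_m.
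\end{equation}

We compute $I_m$ by (c) with $k=m-1$. Consider a partition that separates $a$
from $a'$ and puts $j$ copies of $U$ with $a$, where $1\le j\le m-1$. For
dimension reasons, only $p=j-1$ and $p'=m-j-1$ contribute. By (a), the
contribution is
$$
(-1)^{m-j-1}\eta\big(U^ja,\sB_m(U^{m-j}a')\big)
=-(-1)^j\,\eta\big(U^{m-j}\sB_m(U^ja),a'\big).
$$
There are $\binom mj$ such partitions. The $\psi$-terms at the points $a$ and
$a'$ are given by the same expression with $j=0$ and $j=m$. By (a), all the
remaining terms depend on $a,a'$ only through the product $aa'$. Hence
$$
I_m=-(\ad U)^m(\sB_m)+y_m,
$$
where $y_m$ is multiplication by an element of $Z$.

The composition of (\ref{dict}) with $\phi$ sends $\chi_\tau$ to a multiple of
the central idempotent of $\tau$. So $U$ and $y_m$ are diagonal in the basis
$\chi_\tau$. The operator $\sB_m$ becomes multiplication by the class function
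$b_m(g)=\sum_jB_m(\theta_j(g^{-1}))/m!$. Thus for $\sigma\ne\tau$,
$$
\sum_{m\ge2}\frac{A_m(u)_{\sigma\tau}}{m!}
=-\hbar\sum_{m\ge2}\frac{x_{\sigma\tau}^m}{m}\,
\la b_m\chi_\tau,\chi_\sigma\ra.
$$
Now differentiate. The expansion
$e^{\theta x}/(e^x-1)=\sum_{m\ge0}B_m(\theta)x^{m-1}/m!$ shows that
$\sum_{m\ge2}b_mx^{m-1}=\beta(x)$. This gives the off-diagonal entries.

The unit axiom gives $\Omega\rho=0$, which determines the diagonal entries.
Finally, the term $1/x$ in (\ref{beta}) does not depend on $g$, so it drops
out of the off-diagonal entries. This gives the last assertion.
\end{proof}

\begin{example}\label{Sn}
Let $W=S_n$, $\h=\CC^n$, and let $\nu_l(g)$ be the number of $l$-cycles of
$g$. Then $\beta(x)=\sum_l\nu_l\,(\frac12\coth\frac x{2l}-\frac lx)$. Let
$\sigma\ne\tau$. By the Murnaghan--Nakayama rule,
$\la\nu_l\chi_\tau,\chi_\sigma\ra$ is either zero for all $l$, or nonzero for
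exactly two values $l,l'$. In the latter case
$l\la\nu_l\chi_\tau,\chi_\sigma\ra=-l'\la\nu_{l'}\chi_\tau,\chi_\sigma\ra$ and
$h_\sigma-h_\tau=\pm cll'$. Substituting, we find
$$
\Omega=\pi\sum_l\big(l^2\cot\pi lc-l\cot\pi c\big)\,\nu_l\,dc.
$$
This is the formula of \cite{OP,BG}.
\end{example}

\subsection{Residues}

The \emph{residue of $\Omega$ at $c$} is the residue at $t=1$ of its pullback
under $t\mapsto tc$. No polar hyperplane passes through $0$, so this is the
sum of the residues along the polar hyperplanes containing $c$.

\begin{proposition}\label{residue}
(i) The residue of $\Omega$ at $c$ is the matrix $R$ of (\ref{R}). The form
$\Omega$ is regular at $c$ if and only if $R=0$.

(ii) The operator $R$ commutes with multiplication by $f$.

(iii) The operators $R$ commute with restriction to parabolic subgroups and
with induction from them.
\end{proposition}

\begin{proof}
(i) The function $\beta(x)$ is regular at $0$. Its other poles are the points
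$x=2\pi ik$, $k\in\ZZ\setminus\{0\}$, where the residue is $p_k$. So the
off-diagonal entries of the residue are $-J_{\sigma\tau}$, and $\Omega$ is
regular at $c$ if and only if they all vanish. The diagonal entries follow
from $\Omega\rho=0$.

(ii), (iii) By Proposition \ref{vanish}, for $m\ge2$ we have
$$
(A_m(u)a)(g')=\hbar\sum_{gs_1\cdots s_m=g'}\mu(g,s_1,\dots,s_m)\,
a(g)u(s_1)\cdots u(s_m),
$$
where only balanced tuples occur. The number $\mu$ is
$(-1)^e(m-1)!\int_Y\ch_{m-1}(R\pi_*\h)$, divided by the degree of $Y$ over
$\overline M_{0,m+2}$. It does not depend on the ambient group, because
extension of the structure group is a finite map that preserves $R\pi_*\h$.
It is also unchanged by removing a trivial summand from $\h$.

For a balanced tuple, $f(g)=f(g')$. If moreover $g'\in W_b$, then
$b\in\h^{g'}=\h^G$, so the whole tuple lies in $W_b$. Hence $A_m(u)$ commutes
with $f$ and with restriction to $W_b$. The same then holds for $\Omega$, by
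analytic continuation, and for its residue. Since $R$ is real and symmetric,
the statement about induction follows by Frobenius reciprocity.
\end{proof}

\section{Residues and supports}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $W\subset GL(\h)$ be a finite group, $c$ any parameter, and $R$ the
residue of $\Omega$ at $c$.

(i) $R$ is a positive semidefinite symmetric integer matrix. Its
indecomposable diagonal blocks are the blocks of $\OO_c$, and its diagonal
entries $\delta(\tau)$ are constant on blocks.

(ii) Let $L\in\OO_c$ be irreducible, $j=\codim L$, and let $b$ be a generic
point of a component of $\Supp L$ of codimension $j$. For a constituent
$L(\tau')$ of $\Res_bL$, put $\varepsilon(L)=j+\delta(\tau')$, where $\delta$
is computed for $W_b$. Then $\varepsilon(L)$ does not depend on the choices,
and
$$
R[L]-\varepsilon(L)[L]\in K_{j+1}.
$$

(iii) We have $\varepsilon(L)=0$ if $j=0$, and $\varepsilon(L)>j$ if $j>0$.
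\end{theorem}

The proof occupies the next three subsections.

\subsection{Finite dimensional modules}

Suppose that $W$ is saturated, and let $B$ be a block. For $\sigma,\tau\in B$,
the number $k=h_\sigma-h_\tau$ is an integer, and
\begin{equation}\label{central}
\zeta|_\sigma=\zeta^{-k}\,\zeta|_\tau\quad\text{for all }\zeta\in\mu_N,
\end{equation}
as an equality of scalars. Indeed, this holds whenever
$\sigma\subset S^k\h^*\otimes\tau$.

\begin{proposition}\label{fd}
For any $W$, the function $\delta$ is integer valued and constant on blocks.
If $n>0$, then $n+\delta>0$. If $L(\tau)$ is finite dimensional, then
$R[L(\tau)]=(n+\delta(\tau))[L(\tau)]$.
\end{proposition}

\begin{proof}
The case $n=0$ is trivial. By Lemma \ref{scalars} and Corollary \ref{blocks},
we may assume that $W$ is saturated. Then
$p_k(g)=\sum_{\zeta\in\mu_N}\zeta^{-k}f(\zeta^{-1}g)$. Let $\sigma,\tau\in B$
and $k=h_\sigma-h_\tau$. Substituting $\zeta g$ for $g$ in each term and using
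(\ref{central}), we get
$$
\la p_k\chi_\tau,\chi_\sigma\ra=N\la f\chi_\tau,\chi_\sigma\ra.
$$
This includes the case $k=0$, where $p_0=n$. So if $\Pi$ is the orthogonal
projection to $K_B$, then
\begin{equation}\label{casimir}
n+J=N\,\Pi f\quad\text{on }K_B.
\end{equation}

The operator $R$ commutes with $\Pi$ and $f$, hence with $J$. Therefore
${\rm diag}(\delta)$ commutes with $J$, and $\delta$ is constant on $B$ by
Corollary \ref{blocks}.

Put $\rho_B=\Pi\rho$. Then $J\rho_B=\delta\rho_B$. So $\delta$ is a rational
eigenvalue of an integer matrix, hence an integer. Also
$$
(n+\delta)\la\rho_B,\rho_B\ra=N\la f\rho_B,\rho_B\ra>0,
$$
since $f\ge0$, $f(1)=n$ and $\rho_B(1)>0$.

Finally, if $L$ is finite dimensional, then $\Res_bL=0$ for $b\ne0$. So the
function $[L]$ vanishes wherever $f>0$, that is, $f\cdot[L]=0$. Now
(\ref{casimir}) gives $J[L]=-n[L]$.
\end{proof}

\begin{lemma}\label{type}
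Let $L$ be irreducible and $j=\codim L$. There is a number $\varepsilon(L)$
such that $j+\delta(\tau')=\varepsilon(L)$ for every parabolic subgroup $W_b$
of rank $j$ and every constituent $L(\tau')$ of $\Res_bL$.
\end{lemma}

\begin{proof}
Choose $b_0\in\Supp L$ whose stabilizer has rank $j$. By (\ref{codim}), the
nonzero module $\Res_{b_0}L$ is finite dimensional. Let $L'$ be an irreducible
quotient of it, and let $\varepsilon$ be the eigenvalue of $R$ on $[L']$. By
adjunction, $L$ embeds in $\Ind_{b_0}L'$.

If $W_b$ has rank $j$, then $M=\Res_b\Ind_{b_0}L'$ is finite dimensional by
(\ref{codim}). By Proposition \ref{residue}(iii), $R[M]=\varepsilon[M]$. The
classes of finite dimensional irreducible modules are linearly independent
eigenvectors of $R$. So every constituent of $M$ has eigenvalue $\varepsilon$.
In particular, this holds for the constituents of $\Res_bL\subset M$.
\end{proof}

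\subsection{Graded traces}

Restriction of class functions loses information, so we need a lemma that lets
us recover supports from it. The proof adapts the reduction of traces to the
group algebra in \cite{KT} to the graded traces of \cite{KMP}. The role of
scalars is related to the necessary condition for finite dimensionality in
\cite{GGJL}.

\begin{lemma}\label{traces}
Let $W$ be saturated and $v\in K_B$. If $v(g)=0$ whenever $f(g)>0$, then
$v\in K_n$.
\end{lemma}

\begin{proof}
Write $v=\sum v_\tau\chi_\tau=\sum n_L[L]$. Choose $h_0$ so that
$m_\tau=h_\tau-h_0\in\ZZ_{\ge0}$ for $\tau\in B$, and let $L_m$ be the
$\eu$-weight space of $L$ of weight $h_0+m$. For $a\in H$ with degree zero
component $a^0$, put
$$
T(a)=\sum_Ln_L\sum_{m\ge0}q^m\tr(a^0|_{L_m})\in\CC[[q]].
$$
Then $T(a'a)=q^{\deg a'}T(aa')$ for homogeneous $a'$, and
$T(\eu a)=(q\partial_q+h_0)T(a)$. For $g\in W$ we have
$$
T(g)=\frac{y(g)}{D(g)},\qquad y(g)=\sum_\tau v_\tau q^{m_\tau}\chi_\tau(g),
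\qquad D(g)=\det(1-qg|_{\h^*}).
$$
Let $F_m\subset H$ be spanned by the elements $\xi_1\cdots\xi_lg$ with
$l\le m$, $\xi_i\in\h\oplus\h^*$ and $g\in W$.

{\bf Step 1: rationality.} Let $\xi$ be an eigenvector of $g$ in $\h$ or
$\h^*$, with eigenvalue $\lambda$ and degree $d=\pm1$. Let $a$ be a product of
$m-1$ vectors. Then $T(\xi ag)=\lambda q^dT(a\xi g)$, so
\begin{equation}\label{reduce}
T(\xi ag)=\frac{\lambda q^d}{1-\lambda q^d}\,T([a,\xi]g),
\qquad[a,\xi]g\in F_{m-2}.
\end{equation}
The coefficient is regular at $0$ and $\infty$, and its pole lies in $\mu_N$.
By induction, every $T(a)$, $a\in H$, is a rational function with finite poles
only in $\mu_N$, of degree at most $m_0=\max m_\tau$.

{\bf Step 2: each $T(g)$ is regular at $q=1$.} We have
$q\partial_qy(g)=(n/2-h_0)y(g)-\sum_sc'_sy(sg)$. Hence
$$
q\partial_qT(g)=\Big(\frac n2-h_0-\frac{q\partial_qD(g)}{D(g)}\Big)T(g)
-\sum_sc'_s\frac{D(sg)}{D(g)}\,T(sg).
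$$
Here $D(g)$ vanishes to order $f(g)$ at $q=1$, and $|f(sg)-f(g)|\le1$.

Suppose the largest order of a pole of the functions $T(g)$ at $1$ is $p\ge1$.
Among the $g$ attaining it, choose one with $f(g)$ minimal. The ratio
$D(sg)/D(g)$ has a pole only if $f(sg)=f(g)-1$, and then $T(sg)$ has a pole of
order less than $p$. So the sum over $s$ has a pole of order at most $p$.
Comparing the coefficients of $(q-1)^{-p-1}$ gives $p=f(g)$. But $y(g)$ takes
the value $v(g)=0$ at $q=1$, so $p<f(g)$. This is a contradiction.

{\bf Step 3: each $T(\xi_1\cdots\xi_mg)$ is regular at $q=1$.} We argue by
induction on $m$, and for fixed $m\ge1$ by induction on $f(g)$. Since the
claim is known on $F_{m-1}$, the polar part at $1$ of $T(\xi_1\cdots\xi_mg)$
defines a linear map $\Phi$ on $S^m(\h\oplus\h^*)$.

By (\ref{reduce}), $\Phi$ kills each monomial containing an eigenvector of $g$
with eigenvalue $\ne1$. So it factors through the projection to
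$S^m(V\oplus V^*)$, where $V=\h^g$ and $V^*=(\h^*)^g$.

Let $x\in V^*$, $y\in V$ and $\xi_i\in V\oplus V^*$. The element $xy$ has
degree $0$ and commutes with $g$. Therefore $T([xy,\xi_1\cdots\xi_m]g)=0$.
Expand this commutator using the defining relation. The terms without
reflections give the action of $x\otimes y\in\mathfrak{gl}(V)$ on the
monomial. Every other term is a product of $m$ vectors and $sg$, for a
reflection $s$ with $\alpha_s|_V\ne0$.

For such $s$ we have $f(sg)<f(g)$. Indeed, take a $W$-invariant Hermitian form
on $\h$. If $sgw=w$, then $gw-w=s^{-1}w-w$ lies in
$V^\perp\cap\CC\alpha_s^\vee=0$. So $w\in V\cap\ker\alpha_s$.

By the induction hypothesis, the terms with reflections are regular at $1$.
Thus $\Phi$ kills $\mathfrak{gl}(V)\cdot S^m(V\oplus V^*)$, and so is
determined by its values on the $\mathfrak{gl}(V)$-invariants. There are no
nonzero invariants for odd $m$. For even $m$ they are spanned by the
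projection of $(\sum x_iy_i)^{m/2}$. The value of $\Phi$ on it is the polar
part of $T(\eu^{m/2}g)=(q\partial_q+h_0)^{m/2}T(g)$, which vanishes by Step 2.
So $\Phi=0$.

{\bf Step 4.} By (\ref{central}), for $\zeta\in\mu_N$ the function
$T(a\zeta)(q)$ is a nonzero constant multiple of $T(a)(\zeta^{-1}q)$. So by
Step 3, $T(a)$ has no poles in $\mu_N$. By Step 1, it is a polynomial of
degree at most $m_0$. Hence
$$
\sum_Ln_L\tr(a^0|_{L_m})=0\quad\text{for all }a\in H,\ m>m_0.
$$
If $L$ is infinite dimensional, choose $m>m_0$ with $L_m\ne0$. By the density
theorem, some $a\in H$ acts as the identity on $L_m$ and as zero on $L'_m$ for
the other irreducible modules $L'$ of the block. Therefore $n_L=0$.
\end{proof}

\begin{corollary}\label{detect}
Let $W$ be saturated, $v\in K_B$ and $j\le n$. If $v|_{W_b}\in K_j(W_b)$ for
all $b\ne0$, then $v\in K_j(W)$.
\end{corollary}

\begin{proof}
By (\ref{codim}), restriction and induction preserve the subspaces $K_j$.
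These subspaces are compatible with the decomposition into blocks. So after
subtracting an element of $K_j\cap K_B$, we may assume that $v\perp K_j(W)$.

By Frobenius reciprocity, $v|_{W_b}\perp K_j(W_b)$. Hence $v|_{W_b}=0$ for all
$b\ne0$. By Lemma \ref{traces}, $v\in K_n\subset K_j$, and therefore $v=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We prove (ii) by induction on $n$, the case $n=0$ being trivial. The number
$\varepsilon=\varepsilon(L)$ is well defined by Lemma \ref{type}. If $j=n$,
the claim is Proposition \ref{fd}. So let $j<n$.

Suppose first that $W$ is saturated, and put $v=(R-\varepsilon)[L]$. This
vector lies in the block of $L$. Let $b\ne0$, and let $L_i$ be the composition
factors of $\Res_bL$. They satisfy $\codim L_i\ge j$, and by Proposition
\ref{residue}(iii),
$$
v|_{W_b}=\sum_i(R-\varepsilon)[L_i].
$$
Since $\dim\h/\h^{W_b}<n$, the induction hypothesis applies to each $L_i$. If
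$\codim L_i>j$, it shows that $(R-\varepsilon)[L_i]\in K_{j+1}(W_b)$.

If $\codim L_i=j$, choose a parabolic subgroup $P\subset W_b$ of rank $j$ on
which $[L_i]$ is nonzero. It is also a parabolic subgroup of $W$ of rank $j$.
As $[L]|_P$ is the sum of the effective classes $[L_i]|_P$, the constituents
of the restriction of $L_i$ are among those of the restriction of $L$. So
$\varepsilon(L_i)=\varepsilon$, and again
$(R-\varepsilon)[L_i]\in K_{j+1}(W_b)$. Corollary \ref{detect} now gives
$v\in K_{j+1}(W)$.

For general $W$, extend $L$ to a module $\widetilde L$ for a saturated group
$\widetilde W$. Lemma \ref{scalars} gives
$(R-\varepsilon(\widetilde L))[L]\in K_{j+1}(W)$. Restrict this to a parabolic
subgroup of rank $j$ on which $[L]\ne0$. The restriction kills $K_{j+1}$, so
$\varepsilon(\widetilde L)=\varepsilon(L)$. This proves (ii).

By (ii), the eigenvalues of $R$ are the numbers $\varepsilon(L)$. If $j=0$,
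then $W_b=1$ and $\varepsilon(L)=0$. If $j>0$, then $\varepsilon(L)>0$ by
Proposition \ref{fd} applied to $W_b$. So $R$ is positive semidefinite. The
rest of (i) is contained in Corollary \ref{blocks} and Proposition \ref{fd}.

For (iii), apply (i) to $W_b$. We get $\delta(\tau')\ge0$, and
$\delta(\tau')=0$ only if the whole row of $\tau'$ vanishes. In that case
$\tau'$ is alone in its block, so $L(\tau')=\Delta(\tau')$. This is impossible
for $j>0$, since $L(\tau')$ is finite dimensional. The theorem is proved.

\subsection{Consequences}

\begin{corollary}\label{BO}
(i) The quantum connection of $X$ is regular at $c$ if and only if $\OO_c$ is
semisimple.

(ii) The image of $R$ is spanned by the classes of the irreducible modules
whose support is not all of $\h$. In particular, their number is $\rk R$.

(iii) If $W$ is a complex reflection group, then $\dim\ker R$ is the number of
irreducible representations of the Hecke algebra of $W$ at the parameter
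corresponding to $c$.

(iv) The monodromy of the quantum connection around $c$, along the line
$t\mapsto tc$, has eigenvalues $\exp(2\pi i\,\varepsilon(L)\hbar/z)$, one for
each irreducible $L\in\OO_c$.
\end{corollary}

\begin{proof}
By Propositions \ref{sum} and \ref{residue}, the connection is regular at $c$
if and only if all standard modules are irreducible. By BGG reciprocity
\cite{GGOR}, this means that $\OO_c$ is semisimple. This proves (i).

By Theorem \ref{main}, $R$ maps $K$ to $K_1$ and is invertible on $K_1$. This
gives (ii). The KZ functor identifies the quotient of $\OO_c$ by its torsion
modules with the category of finite dimensional modules over the Hecke algebra
\cite{GGOR,Lo}. So (iii) follows from (ii).

For (iv), note that the pulled back connection has a simple pole at $t=1$,
with residue $-(\hbar/z)R$.
\end{proof}

\begin{example}
Let $W=S_n$ and $c=r/m$ in lowest terms, with $m\ge2$. By Example \ref{Sn},
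$R$ is multiplication by $\sum_{m\mid l}l\nu_l$. The finite dimensional module
for $S_m$ on $\CC^{m-1}$ has eigenvalue $m$. So a module whose support has
generic stabilizer $S_m^k$ has codimension $k(m-1)$ and $\varepsilon=km$. This
recovers the count and the proportionality found in \cite[Section 4.3]{BE}.
\end{example}

\begin{example}
Let $W$ be cyclic and $\h=\CC$. On a block with $m$ elements, all off-diagonal
entries of $R$ equal $-1$, and $\delta=m-1$. The eigenvalues are $0$ (once)
and $m$ ($m-1$ times, corresponding to the finite dimensional modules). So in
general $\varepsilon(L)$ is not determined by the codimension of the support.
\end{example}

\begin{example}
Let $W=B_2$ and $c=1/2$. The reflection representation is alone in its block.
On the four linear characters, $R$ is the Laplacian of a $4$-cycle, with
eigenvalues $0,2,2,4$. These correspond to one module with full support, two
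modules supported on lines, and one finite dimensional module.
\end{example}

\end{document}
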